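\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand\PHI{\boldsymbol\Phi}
\newcommand\Erw{\mathrm{E}}
\newcommand\pr{\mathrm{P}}
\newcommand\TT{\mathbb{T}}
\newcommand\eps{\varepsilon}
\newcommand\head[1]{\smallskip\noindent{\bf\em #1}}

\begin{document}
\title{\bf Solving Random $k$-SAT Beyond the Clustering Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The set of satisfying assignments of a random $k$-SAT formula falls apart long before it becomes empty. For large $k$, at clause density $\frac{2^k}k(\ln k+\ln\ln k+\gamma)$, clustering begins at $\gamma\approx0.871$. The solution space is provably shattered from $\gamma=0.962$ on, and typical solutions become rigid at $\gamma=1$ (Wang, Yin, Yu, Zhang 2026). Clustering has long been suspected to be the barrier for efficient algorithms, the best of which reaches density $(1-o_k(1))2^k\ln k/k$ (Coja-Oghlan 2010). We give a polynomial time algorithm that succeeds for every $\gamma<1$ and all large $k$. It thus crosses the clustering and shattering thresholds and matches the rigidity threshold up to $o(2^k/k)$. The algorithm inserts the clauses one at a time while maintaining a long chain of assignments. Its analysis rests on a conservation law, which shows that such a chain cannot freeze even where a single typical solution is trapped.
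\end{abstract}

\section{Introduction}

The cavity method of statistical physics predicts that a random $k$-SAT formula passes through several phase transitions as clauses are added~\cite{pnas}. It also suggests that these transitions decide when solutions can be found efficiently. The structural half of this picture is now largely proved. Coja-Oghlan and Panagiotou~\cite{CP} located the satisfiability threshold up to an additive constant, Ding, Sly and Sun~\cite{DSS} determined it for large $k$, and Carenini~\cite{Car} proved that it exists for all $k$. Recently Wang, Yin, Yu and Zhang~\cite{WYYZ} located the transitions at which the solution space loses its connectivity.

The algorithmic half has lagged behind. Formulas remain satisfiable up to density $2^k\ln2-O(1)$, but the best polynomial time algorithm for large $k$ is still {\tt Fix}~\cite{Fix}, which reaches $(1-o_k(1))2^k\ln k/k$. To leading order this is where the solution space shatters~\cite{Barriers}. The coincidence has fostered the belief that clustering is what stops efficient algorithms (see the discussion in~\cite{BH}). A competing proposal~\cite{ZK} is that clustering can be overcome, and that the real obstacle is the appearance of frozen variables. In random $k$-SAT the two transitions differ only in the \emph{third} term of their expansions, and no algorithm was known to match even the second.

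The contribution of this paper is an algorithm that passes the first transition and gets asymptotically all the way to the second.

To state the result, let $\PHI=\PHI_k(n,m)$ be a formula with $m$ clauses over $n$ variables whose $km$ literals are uniform and independent. Its \emph{density} is $r=m/n$. An event holds \emph{w.h.p.}\ if its probability tends to $1$ as $n\to\infty$ with $k$ fixed. Put
$$r_k(\gamma)=\frac{2^k}k\,(\ln k+\ln\ln k+\gamma).$$
The following is shown in~\cite{WYYZ} for large $k$ and densities up to $2^k(\ln2-1/\ln k)$.
\begin{itemize}
\item The \emph{clustering} (reconstruction) threshold is $r_k(\gamma_*+o_k(1))$, where $\gamma_*\approx0.871$.
\item From $r_k(\ln\frac{34}{13})$ on, where $\ln\frac{34}{13}\approx0.9614$, the solution space is \emph{shattered} w.h.p. That is, it splits into regions at mutual distance $\Omega(n)$, each holding an exponentially small fraction of the solutions, and every path of single flips between two regions meets an assignment that violates $\Omega(n)$ clauses.
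\item The \emph{rigidity} threshold is $r_k(1+o_k(1))$. Beyond it, most variables of a typical solution cannot be changed without changing $\Omega(n)$ others.
\end{itemize}

\begin{theorem}\label{thm}
For every $\gamma<1$ there is $k_0$ such that for each $k\geq k_0$ there is a randomized polynomial time algorithm that finds a satisfying assignment of $\PHI$ w.h.p.\ whenever $r\leq r_k(\gamma)$.
\end{theorem}

With probability $\Omega(1)$ no clause of $\PHI$ repeats a variable. Hence the theorem also holds for clauses on distinct variables, which is the model of~\cite{WYYZ}. In that model we obtain

\begin{corollary}
Let $\ln\frac{34}{13}\leq\gamma<1$ and let $k$ be large. At density $r_k(\gamma)$, w.h.p.\ the solution space is shattered and yet a satisfying assignment is found in polynomial time.
\end{corollary}

The exponent of the running time is an absolute constant. Its leading factor grows very fast with $k$, and we make no claim of practicality. The proof of Theorem~\ref{thm} does not use~\cite{WYYZ}.

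\section{Chains of solutions}

\head{Cascades.}
A variable \emph{supports} a clause if it provides the only true literal. Under a typical solution at density $r_k(\gamma)$, a variable supports about ${\rm Po}(c)$ clauses, where $c=\ln k+\ln\ln k+\gamma$. It can be flipped if it supports none. A flip gives a second true literal to about $kc$ supported clauses, and thereby frees about $kce^{-c}\approx e^{-\gamma}$ other variables. Thus flips spread like a Poisson branching process with mean $\lambda=e^{-\gamma}$, which dies out if $\gamma>0$.

However, the expected number of $N$-vertex subtrees at the root of this process is $\lambda^{N-1}N^{N-1}/N!\approx(e\lambda)^N$. This grows exponentially for all $\gamma<1$. So long cascades are plentiful in expectation, although a typical solution rarely admits one. We will therefore work with atypical solutions that come with a long chain $\sigma_0,\ldots,\sigma_L$ of further solutions. The flips along the chain are grouped into $N$-vertex cascades, which we call \emph{molecules}.

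\head{Why a chain melts.}
Disclose the chain far away from a given variable, and ask how much this tells about the flips nearby. The expected local free energy of a molecule turns out to be nearly independent of the time at which it flips. Indeed, postponing a molecule turns some of its successors into predecessors, and the two effects cancel by symmetry. If many flips could be recovered, then the free energy per variable would be at most about $-1$ at the beginning of the chain. At the end it is at least about $\ln\lambda$. For $\lambda>1/e$ this is impossible.

\head{From melting to an algorithm.}
It follows that many of the $k$ variables of a new random clause can be re-randomized by local changes to the chain. The clause can then be absorbed at an entropy cost extremely close to the first moment cost. This keeps the algorithm close to a planted model throughout. A last step repairs the few clauses that remain violated.

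\head{Is rigidity the barrier?}
Our construction stops at $\gamma=1$, where the expected number of large cascades collapses. We suspect that no local or low-degree algorithm gets further, but we prove no hardness result here.

\section{Related work}

Simple greedy algorithms reach density $\Theta(2^k/k)$~\cite{CR}, and {\tt Fix}~\cite{Fix} gains the factor $\ln k$. Survey Propagation guided decimation fails at $(1+o_k(1))2^k\ln k/k$~\cite{Het}. Low-degree polynomials fail at about $4.911\cdot2^k\ln k/k$~\cite{BH,HS}. In other problems, algorithms are known to work where typical solutions are, or are predicted to be, clustered. Examples are $3$-coloring~\cite{AM} and the binary perceptron~\cite{ALS}.

The idea of postponing clustering by reweighting the solutions comes from physics~\cite{Bal,BRS}. For hypergraph $2$-coloring, Budzynski and Semerjian computed the constant $\gamma_*$~\cite{BS1} and argued that a suitable bias increases it~\cite{BS2}. These arguments are not rigorous, but they are the closest precedent for Theorem~\ref{thm}. Chains of nearby solutions have been studied heuristically for the perceptron~\cite{Bar}.

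Our conservation law is a relative of the shift argument that proves threshold saturation for spatially coupled codes and formulas~\cite{KRU,YJNP,HMU}. There the instance is built with a one-dimensional structure. Here the instance is the usual one, and only the hidden chain has such a structure. Adding constraints one by one with local updates is an established sampling strategy~\cite{Eft}. The comparison with a planted model goes back to~\cite{Barriers}. The recursion in Section~\ref{sec:amp} is in the spirit of~\cite{Sly}, and the repair trees of Section~\ref{sec:rep} are those of~\cite{Sem,WYYZ}.

\section{Preliminaries}

We use standard facts about a Poisson process $\Pi$ with finite intensity $\pi$~\cite{LP}. These are the Mecke formula, the identity $\Erw\prod_{x\in\Pi}g(x)=\exp\int(g-1)\,d\pi$, and the following two.
\begin{itemize}
\item The derivative of $\Erw f(\Pi)$ as $\pi$ moves in direction $\pi'$ is $\int\Erw[f(\Pi+x)-f(\Pi)]\,\pi'(dx)$.
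\item The $\chi^2$-divergence of the process with intensity $(1+g)\pi$ from $\Pi$ is $\exp(\int g^2d\pi)-1$.
\end{itemize}

The \emph{overlap} of two laws is $\int\min(dP,dP')$. It is at least $\frac12(\int\sqrt{dP\,dP'})^2$, and it is supermultiplicative under products.

For measures $A,W$ on a finite set, where $A$ has mass at most $1$, let $D(A\|W)=\sum A\ln(A/W)$. By Jensen's inequality, every function $V$ satisfies
\begin{equation}\label{eq:ent}
\sum AV\leq D(A\|W)+1+\ln^+\sum_{{\rm supp}\,A}We^V.
\end{equation}

\begin{fact}\label{hall}
W.h.p., for all $j\leq n/100$, no set of $j$ variables contains all variables of more than $j$ clauses of $\PHI$.
\end{fact}
\begin{proof}
For $r\leq2^k$ the union bound is $\sum_j\binom nj\binom m{j+1}(j/n)^{k(j+1)}\leq\sum_j\frac jn[e^22^k(j/n)^{k-2}]^{j+1}=o(1)$.
\end{proof}

\noindent{\bf Notation.}
We may assume that $\gamma\geq0$ and, by adding random clauses, that $m=\lfloor r_k(\gamma)n\rfloor$. From now on
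$$\gamma'=\tfrac{1+\gamma}2,\qquad\lambda=e^{-\gamma'}\in(1/e,1),\qquad c=\ln k+\ln\ln k+\gamma',\qquad\bar r=2^kc/k,\qquad\kappa=(k-1)c.$$
Thus $\kappa e^{-c}\to\lambda$ as $k\to\infty$. We choose a large integer $N$ depending on $\gamma$, then a large integer $L$, then a large $k$, and finally let $n\to\infty$. Set
$$U=N^2,\quad\mu=\frac U{N^{N-1}L},\quad\varphi=\frac U\kappa,\quad\eps=2^{-k},\quad R=\lceil\ln^2k\rceil,\quad\beta=e^{-k^{1/4}},\quad\delta=e^{-k^{1/2}}.$$
The symbols $O_k,\Omega_k,o_k$ refer to $k\to\infty$ with $N,L$ fixed. Two variables are at distance one if they share a clause.

\section{The algorithm}

\subsection{The construction}

\head{Labels.}
A \emph{shape} is one of the $N^{N-2}$ trees on $[N]$, rooted at $1$. The \emph{label} of a variable $x$ consists of an initial value $\sigma_0(x)$ and a type. The type is either \emph{constant} or a triple $(\tau,g,i)$ of a shape, a \emph{time} $g\in[L]$ and a \emph{position} $i\in[N]$. In the second case $x$ is \emph{flipping}: it changes its value once, at time $g$. The labels thus define assignments $\sigma_0,\ldots,\sigma_L$.

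Under the \emph{prior}, the initial value is uniform and each flipping type has probability $\mu/\kappa$. So a variable flips with probability $\varphi$. Variables in position $1$ are \emph{marked}, other flipping variables are not, and constant ones are marked with probability $1/N$. Overall a variable is marked with probability $1/N$. Let $\rho$ be the prior of the label given the mark. The algorithm draws independent marks at the outset, and we regard them as part of the formula.

\head{Roles.}
Given the labels, perform the flips of the $k$ literal occurrences of a clause $a$ one at a time, in order of time, breaking ties uniformly at random. Let $\psi_a$ be the probability that $a$ is satisfied throughout. If $j$ occurrences flip, then exactly $j+1$ value patterns are visited. Hence
\begin{equation}\label{eq:lin}
\sum_{\text{signs of }a}(1-\psi_a)=j+1.
\end{equation}

A variable of type $(\tau,g,i)$ carries one \emph{half-bond}, of \emph{kind} $(\tau,g,i,e)$, for each edge $e$ of $\tau$ at $i$. A \emph{configuration} $X$ gives each variable a label and each clause one of three \emph{roles}: \emph{waived}, \emph{ordinary} or \emph{bond}. A bond singles out two slots of the clause. Their variables $u,v$ must have types $(\tau,g,i),(\tau,g,i')$, where $i$ is the parent of $i'$ in $\tau$. Moreover, the literal of $v$ must be the only true one under $\sigma_0$. The bond uses the half-bonds of $u$ and $v$ that belong to the edge $ii'$. Its other $k-2$ variables are \emph{bystanders}. A half-bond is used at most once, and it is \emph{pending} if it is unused.

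A component of the variables under the bonds is a \emph{piece}. A piece is either a single constant variable or a copy of a subtree of a shape. A piece with $N$ variables is a \emph{molecule}.

\head{Weights.}
Let $n_{\rm f}$ count the flipping variables and $n_{\rm p}$ the pending half-bonds, and put $b=(1-1/N)\varphi$. For $0\leq s<1$ define
\begin{equation}\label{eq:w}
w_s(\Phi,X)=e^{ns(c/k+b)}\,e^{scn_{\rm f}}\,(1-s)^{n_{\rm p}}\prod_x\rho(X_x)\prod_{a\text{ waived}}\eps\prod_{a\text{ ordinary}}(1-\eps)\psi_a\prod_{a\text{ bond}}\frac{1-\eps}\mu.
\end{equation}
Let $\PHI_i$ consist of the first $i$ clauses and let $s_i=(1-\eps)i/(\bar rn)$. Note that $1-s_m=\Omega_k(1/\ln k)$.

\head{The procedure.}
\begin{enumerate}
\item Draw the labels independently from $\rho$.
\item For $i=0,\ldots,m-1$ insert the next clause $a$ as follows. Call its $k$-tuple of variables \emph{good} if their radius-$R$ neighborhoods in $\PHI_i$ are disjoint trees of total size at most $\ln n$. If the tuple is not good, waive $a$. Otherwise, let the \emph{block} consist of the variables at distance less than $R$ from the tuple and the clauses that contain them, including $a$. Resample all labels and roles in the block with probability proportional to $w_{s_i}(\PHI_{i+1},\cdot)$, keeping the rest fixed.
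\item Apply the repair procedure of Section~\ref{sec:rep} to $\sigma_0$.
\end{enumerate}
The block is a tree, so Step 2 can be carried out by dynamic programming.

\subsection{The planted model}

Take a random formula with ${\rm Po}(s\bar rn/(1-\eps))$ clauses and weight each pair $(\Phi,X)$ by $w_s$. Let $P_s$ be the resulting measure, normalized.

\begin{lemma}\label{planted}
The normalizing constant is $\Theta(1)$. Under $P_s$ the numbers of pieces of the various labelled forms are independent Poisson variables, conditioned on having total size $n$. The conditioning event has probability $\Theta(n^{-1/2})$. Before conditioning, the number of pending half-bonds of each kind is Poisson with mean $y_s=n\mu(1-s)/\kappa$.

Given the pieces, the bystanders are uniform and independent. The waived and the ordinary clauses form Poisson processes, with the intensity of the random formula multiplied by $\eps$ and by $(1-\eps)\psi$, respectively.
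\end{lemma}
\begin{proof}
Fix the labels and the pieces, and average over the formula by the Mecke formula. By~(\ref{eq:lin}), the clauses other than bonds contribute $e^{-s(cn/k+cn_{\rm f})}$. A bond between two given variables contributes $s\kappa/(n\mu)$. Thus a piece of form $\mathfrak p$ on $j$ given variables has weight $a_{\mathfrak p}n^{1-j}$. Here $a_{\mathfrak p}$ is the product of the priors of its labels, of $(s\kappa/\mu)^{j-1}$, and of a factor $1-s$ per pending half-bond.

This $a_{\mathfrak p}$ is the number of such pieces per variable that results from complete molecules when each bond is kept with probability $s$. Hence $\sum|\mathfrak p|a_{\mathfrak p}=1$ and $\sum a_{\mathfrak p}=1-sb$, and the mean $y_s$ is as stated. Piece counts $(n_{\mathfrak p})$ of total size $n$ have total weight
$$e^{nsb}\frac{n!}{n^n}\prod_{\mathfrak p}\frac{(na_{\mathfrak p})^{n_{\mathfrak p}}}{n_{\mathfrak p}!}=\frac{n!\,e^n}{n^n}\prod_{\mathfrak p}\pr[{\rm Po}(na_{\mathfrak p})=n_{\mathfrak p}].$$
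Stirling's formula and the local limit theorem complete the proof.
\end{proof}

Consequently, the neighborhood of a random variable under $P_s$ converges to the following tree $\TT_s$. The root has a prior label and mark. Below each variable we attach, independently:
\begin{itemize}
\item for each half-bond not used from above, a bond with probability $s$;
\item ${\rm Po}((k-2)sb)$ bonds in which the variable is a bystander;
\item ${\rm Po}(sk\bar r)$ ordinary clauses with uniform signs, each retained with probability $\psi$;
\item ${\rm Po}(\eps sk\bar r/(1-\eps))$ waived clauses with uniform signs.
\end{itemize}
New variables get prior labels, except for the types that a bond dictates. By~(\ref{eq:lin}), the rate of ordinary clauses at a flipping variable is smaller by $sc$ than at a constant one. It follows that the law of the configuration in a finite subtree, given the tree with its signs and marks and given the configuration outside, is proportional to the local factors of~(\ref{eq:w}).

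Call a clause \emph{relevant} if at most two of its literals are constant and true. The \emph{relevant neighborhood} of a variable is its radius-$R$ neighborhood in the formula of relevant clauses, together with the configuration on it. It is \emph{tame} if it is a tree and each of its variables lies in at most $k^4$ relevant clauses.

\begin{lemma}\label{conc}
Let $f\in[0,1]$ be a function of the relevant neighborhood, with mean $\bar f$ on $\TT_s$. Let $f_x$ be its value at $x$ if that neighborhood is tame, and $0$ otherwise. Then $P_s[\sum_xf_x<(\bar f-\beta)n]\leq e^{-4\delta n}$.
\end{lemma}
\begin{proof}
The expected number of relevant clauses at a variable is $O_k(ck^2)$. Except with probability $e^{-\beta^5n}$, each piece count and the number of relevant non-bond clauses are within $\beta^2n$ of their means. Condition on the pieces and on this number.

Coupling the breadth-first explorations shows that the conditional mean of $\frac1n\sum f_x$ is within $(\beta^2+e^{-k})k^{O(R)}+o(1)\leq\beta/2$ of $\bar f$. The remaining randomness consists of at most $k^2n$ independent clauses and marks. By tameness, each of them changes $\sum f_x$ by at most $k^{O(R)}$. Azuma's inequality gives the bound $\exp(-\beta^2nk^{-O(R)})$, which suffices.
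\end{proof}

\subsection{Outline}

The heart of the matter is that a variable remains undetermined with fair probability when everything at distance $R$ is disclosed.

\begin{proposition}\label{melt}
For every $s$ there is a randomized rule that inspects $\TT_s$ and its configuration to depth $R$ and produces side information $\mathcal Y$ with the following properties.
\begin{enumerate}
\item $\mathcal Y$ includes the tree, the labels at depth $R$, and which of their half-bonds are used further down.
\item Either $\mathcal Y$ discloses the whole configuration, or it declares the root \emph{hidden}. Given $\mathcal Y$, a hidden root is constant and its value is uniform.
\item The probability $f$ that the root is hidden, given the tree and the configuration, depends only on the relevant neighborhood. Its mean is at least $k^{-2/5}$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{sec:melt}. In Section~\ref{sec:transfer} we deduce that the algorithm avoids events that are very unlikely in the planted model.

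\begin{proposition}\label{transfer}
Let $\mathcal E$ be a set of formulas with $\pr[\PHI\in\mathcal E]=\Omega(1)$, and let $P_{s_m}[\mathcal B]\leq e^{-3\delta n}$. Then the configuration $X$ after Step 2 satisfies $\pr[(\PHI,X)\in\mathcal B\mid\PHI\in\mathcal E]\leq1/2$.
\end{proposition}

Finally, in Section~\ref{sec:rep} we show

\begin{proposition}\label{repair}
There are a polynomial time repair procedure and a set $\mathcal B$ with $P_{s_m}[\mathcal B]\leq e^{-3\delta n}$ such that the following holds. If $(\Phi,X)\notin\mathcal B$ and $\Phi$ has the property in Fact~\ref{hall}, then the procedure turns $\sigma_0$ into a satisfying assignment.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $\mathcal E$ be the set of formulas that have the property in Fact~\ref{hall} and on which Steps 1--3 succeed with probability less than $1/2$. By Propositions~\ref{transfer} and~\ref{repair}, $\pr[\PHI\in\mathcal E]$ cannot stay bounded away from $0$ along any subsequence. Hence one of $\lceil\ln n\rceil$ independent runs succeeds w.h.p.
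\end{proof}

\section{Proof of Proposition~\ref{melt}}\label{sec:melt}

\subsection{Outline}

Most of the work concerns the tree $\TT$ obtained by setting $s=1$ and omitting the waived clauses. The \emph{state} of a variable is its label together with the set of its \emph{open} half-bonds, those not used below it. A state is \emph{complete} if no half-bond is open, and \emph{bare} if all are. We may also start $\TT$ from any prescribed state of the root.

The \emph{data of height $h$} consist of the tree to depth $h$, with signs and marks, and the states at depth $h$. There are two \emph{pinned} versions of the data, in which all of $\sigma_0$, or all of $\sigma_L$, is disclosed as well.

\begin{proposition}\label{forget}
In both pinned versions, for all sufficiently large $h$,
$$\lim_{k\to\infty}\Erw\big[\pr[\text{root flips}\mid\text{data}]\ \big|\ \text{root flips}\big]\leq\frac{13\ln N}N.$$
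\end{proposition}

Sections~\ref{sec:lim}--\ref{sec:ends} prove this. Section~\ref{sec:amp} combines the two versions and amplifies the result.

\subsection{The limit of large $k$}\label{sec:lim}

Call a variable \emph{inactive} if the data below it force it to be constant with a known value, and \emph{active} otherwise. A clause that has an inactive child with a true literal cannot be a bond, and it has $\psi=1$ whatever the other labels are. Delete these clauses. Delete the inactive children, whose literals are false, from the remaining clauses. The component of the root is the \emph{active tree}. It determines the posterior of the root.

\begin{lemma}\label{sparse}
Fix $h$, and consider pinned or unpinned data. The root is active with probability $O_k(1/\kappa)$. The probability that it is active and some clause of its active tree has two children is $o_k(1/\kappa)$. For a prescribed flipping root state, the latter probability is $o_k(1)$.
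\end{lemma}
\begin{proof}
We use induction on $h$. At height $0$ the active variables are the flipping ones. Suppose that a child with a prior label is active with probability $\alpha/\kappa$, where $\alpha=O_k(1)$.

A surviving clause with no active child makes the root inactive. A constant root has ${\rm Po}(c(1-\alpha/\kappa)^{k-1})$ such clauses. So it has none with probability $(1+o_k(1))\lambda e^\alpha/\kappa$. Independently of this, surviving ordinary clauses with one active child have rate $O_k(1)$. Those with more active children have rate $O_k(1/c)$, and so do bonds with the root as a bystander. A bond of the root itself has an active bystander with probability $O_k(1/c)$. Now apply the induction hypothesis to the active children.
\end{proof}

Consider a pinned version. Rename the literals so that the disclosed assignment is all-true. If it is $\sigma_L$, also reverse time. There is now only one constant state. Apart from the exceptions in Lemma~\ref{sparse}, a clause of the active tree joins a variable $v$ to a child $u$ in one of three ways:
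$$v\vee\neg u\ \ (u\text{ is a \emph{predecessor}}),\qquad\neg v\vee u\ \ (u\text{ is a \emph{successor}}),\qquad v\vee u\ \ (u\text{ is a \emph{rival}}).$$
Before the thinning by $\psi$, each of the three has rate $(1+o_k(1))\kappa$ times the law of the active child. In a bond, the parent in the shape is the predecessor if $\sigma_0$ is pinned, and the successor if $\sigma_L$ is pinned. This is the only difference between the two versions.

The same induction now shows that, as $k\to\infty$, the law of the active tree of an active root, multiplied by $\kappa$, converges in total variation to a finite measure on finite trees. We call this measure \emph{mass}. The law given a flipping root state converges too. Multiply the weight of each variable by $\kappa e^{-c}$ and by the probability of its mark. Then the local factors converge to
\begin{equation}\label{eq:limw}
\begin{array}{ll}
\lambda/N\ \text{ or }\ \lambda(1-1/N)&\text{for a marked or unmarked constant variable,}\\
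\mu&\text{for a flipping label that agrees with the mark,}\\
\psi\ \text{ and }\ 1/\mu&\text{for an ordinary clause and for a bond.}
\end{array}
\end{equation}
{\bf\em Until the end of Section~\ref{sec:ends} we work in this limit.}

Let $Z(\xi)$ be the total weight of the configurations with root state $\xi$. The \emph{message} of the root is $\eta=Z/\sum_{\xi\text{ complete}}Z(\xi)$. Let $\pi=\pi_h$ be the mass distribution of the message of an active root. Let $\eta[g]$ be the sum of $\eta$ over the complete states with time $g$, and put
$$p=\sum_g\eta[g],\qquad\theta_t=\sum_g\eta[g]\min\{1,(t-g+1)_+\}\quad(0\leq t\leq L).$$
By Bayes' rule, the part of $\pi$ that comes from a complete state $\xi$ is $\eta(\xi)\pi$. For any other state, $\eta(\xi)\pi$ is the absolutely continuous part of a measure of mass $\mu$. Hence
\begin{equation}\label{eq:bayes}
\int\eta[g]\,d\pi=\frac UL,\qquad\int p\,d\pi=U,\qquad\int\eta(\xi)\,d\pi\leq\mu\quad\text{for every flipping state }\xi.
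\end{equation}
The limit in Proposition~\ref{forget} equals $Q/U$, where $Q=\int p^2d\pi$.

Finally, the messages that reach a variable with time $g$ through its ordinary clauses form independent Poisson processes. With $t=g-\frac12$, their intensities are
\begin{equation}\label{eq:int}
\theta_t\pi\ \text{ (predecessors)},\qquad(1-\theta_t)\pi\ \text{ (successors)},\qquad(1-p)\pi\ \text{ (rivals)}.
\end{equation}

We need some control of the vector $q_h=Z/\sum_\xi Z(\xi)$, where the sum runs over all states. Below, $C$ denotes constants that depend on $N$ but not on $L$ or $h$.

\begin{lemma}\label{reg}
Prescribe a flipping root state $\xi$. Then $q_h$ converges in law as $h\to\infty$, and $\Erw\ln^2q_h(\xi)\leq C\ln^2L$.
\end{lemma}
\begin{proof}
At finite $k$, give the root a prior proportional to $1-\varphi$ on the constant state and to $\mu/\kappa$ on every flipping state. Then $q_h$ is its posterior, so it is a reverse martingale in $h$. Thus for flipping $\xi'$ and $h<h'$,
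$$\Erw[(q_h(\xi')-q_{h'}(\xi'))^2\mid\xi]\leq\Erw[q_h(\xi')\mid\xi']-\Erw[q_{h'}(\xi')\mid\xi'].$$
As $k\to\infty$, the right side becomes the difference of two terms of a bounded monotone sequence. So the limiting laws form a Cauchy sequence in the Wasserstein metric.

Let $\mathcal A$ be the set of variables reachable from the root by passing to predecessors. It can be read off from the data. If the root flips, then so does all of $\mathcal A$. In this case each member has a Poisson number, of mean at most $U/L$, of ordinary predecessors at each time up to its own. Each of these brings in a group of at most $N$ variables with the same time. Let $M_j(g)$ be the $j$th moment of the total progeny of a group of $N$ variables with time $g$. Then $M_j(g)\leq C+\frac{NU}L\sum_{g'\leq g}M_j(g')$, first for $j=1$ and then for $j=2$. For $L\geq2NU$, Gr\"onwall's inequality gives $\Erw[|\mathcal A|^2\mid\xi]\leq C$.

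Under the enlarged prior, the event $|\mathcal A|\leq a$ has mass at most $C^a$. Indeed, flipping roots have total mass at most $2^NU$. For a constant root, cut $\mathcal A$ at its flipping variables. Constant variables with exactly $j$ predecessors, each of a given description, have mass at most $\lambda$ times the product of the $j$ masses. This is because the factor $e^\alpha$ from the proof of Lemma~\ref{sparse} cancels against the Poisson normalization. So each of the at most $4^a$ plane trees has mass at most $(\lambda+U)^a$.

Bayes' rule now yields $\pr[q_h(\xi)\leq y,\,|\mathcal A|\leq a\mid\xi]\leq yC^a/\mu$. Therefore
$$\pr[-\ln q_h(\xi)\geq\ln(1/\mu)+a(1+\ln C)\mid\xi]\leq\pr[|\mathcal A|>a\mid\xi]+e^{-a},$$
and the moment bound follows.
\end{proof}

\subsection{The conservation law}

For $0\leq t\leq L$ we build a \emph{test molecule} $M_t$. Take $N$ variables, joined by the $N-1$ bond clauses of a uniformly random shape, with only the root of the shape marked. To each of them attach independent Poisson processes of messages with intensities~(\ref{eq:int}).

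Let $Z_t$ be the partition function of $M_t$ for the weights~(\ref{eq:limw}). It sums over all labels of the $N$ variables and over all roles of the inner and the attached clauses, subject to every half-bond being used. The attached variables are weighted by their messages. Put
$$\Xi(t)=\Erw\ln Z_t.$$
For $t=g-\frac12$, the test molecule is a true molecule with time $g$ together with its surroundings.

\begin{lemma}\label{cons}
If $L$ is large enough, then $|\Xi(L)-\Xi(0)|\leq1$ for all large $h$.
\end{lemma}
\begin{proof}
Let $g-1\leq t\leq g$ and $t_*=g-\frac12$. Then $|\theta_t-\theta_{t_*}|\leq\eta[g]/2\leq\min\{\theta_{t_*},1-\theta_{t_*}\}$. By~(\ref{eq:bayes}),
\begin{equation}\label{eq:chi}
\chi^2(M_t\,\|\,M_{t_*})\leq e^{NU/L}-1.
\end{equation}
Moreover, $\ln Z_{t_*}$ is square integrable. Indeed, $\Erw Z_{t_*}<\infty$ by~(\ref{eq:bayes}). From below, the true configuration has weight $\mu\prod\theta_{t_*}\prod(1-\theta_{t_*})\prod(1-p)$, with one product for each of the three processes, and $x\ln^2x$ is bounded on $[0,1]$. Hence $\Xi$ is continuous on $[g-1,g]$, and we may differentiate it in the interior.

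Let $z(\eta,\eta')$ be the partition function of a single clause that joins a predecessor with message $\eta$ to a successor with message $\eta'$. Thus $z$ is the sum of $\psi\,\eta(\xi)\eta'(\xi')$ over complete states, plus the sum of $\eta(\xi)\eta'(\xi')/\mu$ over states with one open half-bond each that the clause can join.

Let $\eta_t$ be the message of a uniformly chosen variable of $M_t$, computed from all of $M_t$. Attaching one more predecessor with message $\eta$ to that variable multiplies $Z_t$ by $z(\eta,\eta_t)$. Attaching a successor multiplies it by $z(\eta_t,\eta)$. As $t$ grows, the intensity of predecessors increases at rate $\eta[g]\pi$, and that of successors decreases at the same rate. Consequently
\begin{equation}\label{eq:der}
\Xi'(t)=\frac{NU}L\,\Erw\left[\ln z(\eta,\eta_t)-\ln z(\eta_t,\eta)\right].
\end{equation}
Here $\eta$ is independent of $\eta_t$ and has law proportional to $\eta[g]\pi$. That is, $\eta$ is the message of a uniformly chosen variable in a true molecule with time $g$.

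We compare $\eta$ with $\eta_{t_*}$. Let $h\geq N$, and cut the $N-1$ true bonds of either molecule. Each of its variables becomes the root of an independent tree, started from its bare state $\xi_i$, of a height between $h-N$ and $h+1$. Both messages are the same function of the $N$ resulting vectors $q^{(i)}$.

In this normalization the true configuration has weight $\mu^{1-N}\prod_iq^{(i)}(\xi_i)$. All configurations together, with open half-bonds allowed, weigh at most $2^N\mu^{1-N}$. So the function is continuous where all $q^{(i)}(\xi_i)>0$. Further, $z$ is at least half the product of the entries of the two true states. Therefore
$$|\ln z(\eta,\eta_{t_*})|,\ |\ln z(\eta_{t_*},\eta)|\ \leq\ C\ln L-\sum\ln q^{(i)}(\xi_i),$$
where the sum runs over both molecules.

By Lemma~\ref{reg}, both logarithms have $L^2$-norm at most $C\ln L$, and $\eta$ and $\eta_{t_*}$ have the same limit law as $h\to\infty$. Hence the expectation in~(\ref{eq:der}) tends to $0$ at $t=t_*$. By~(\ref{eq:chi}) and Cauchy--Schwarz, replacing $t_*$ by $t$ changes it by at most $CL^{-1/2}\ln L$. Integrating over $t$ gives $\limsup_h|\Xi(L)-\Xi(0)|\leq CL^{-1/2}\ln L$.
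\end{proof}

\subsection{Proof of Proposition~\ref{forget}}\label{sec:ends}

We evaluate $\Xi$ at the two ends. Put $\ell=\int(1-p)\ln(1-p)\,d\pi$.

At $t=L$ the successors have intensity $(1-p)\pi$. The configuration in which all $N$ variables are constant has weight at least $\frac{\lambda^N}{eN}\prod_{\rm successors}(1-p)$. Thus
\begin{equation}\label{eq:endL}
\Xi(L)\geq\ln\frac{\lambda^N}{eN}+N\ell.
\end{equation}

At $t=0$ no predecessors are attached, and the successors have intensity $\pi$. Let $K_v=\prod(1-p)$, with the product taken over the rivals of $v$. The rivals contribute $K_v$ if $v$ flips and $1$ otherwise. We sort the configurations by their set $S$ of constant variables:
$$Z_0=\Big(\prod_vK_v\Big)\sum_SY_S\prod_{v\in S}K_v^{-1}.$$
The $Y_S$ are independent of the $K_v$. We have $\Erw\ln K_v=\ell$. Since $\sqrt{1-p}\leq1-p/2-p^2/8$, we also have
\begin{equation}\label{eq:K}
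\Erw K_v^{-1/2}=\exp\int\big(\sqrt{1-p}-(1-p)\big)\,d\pi\leq e^{U/2-Q/8}.
\end{equation}

\emph{Case 1: $S=\emptyset$.} The marked variable has position $1$ and the others do not. We claim that the $N$ variables form a single molecule. If $\sigma_0$ is pinned, every unmarked variable needs a bond to a predecessor, and its parent in the test molecule is the only candidate. If $\sigma_L$ is pinned, the molecule of the marked variable consists of $N$ variables reachable from it through predecessors, and only the $N$ test variables are reachable. This proves the claim.

There are $L(N-1)!$ ways to label this molecule, each of weight $\mu^N\mu^{1-N}=\mu$. The attached clauses are then ordinary and contribute at most $1$. Hence
$$Y_\emptyset\leq L(N-1)!\,\mu=UN!/N^N.$$

\emph{Case 2: $S\neq\emptyset$.} The successors of a variable in $S$ contribute $\prod(1-p)$, which has mean $e^{-U}$. For a variable outside $S$, prescribe its label and the half-bonds to be joined to attached successors. By~(\ref{eq:bayes}) and the Mecke formula, its successors then contribute at most $1$ on average.

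There are at most $2^N$ ways to decide which inner clauses are bonds. A resulting component with $j$ flipping variables has at most $N^jN^{N-2}L$ labellings, each of weight $\mu$. So its total weight is at most $N^jU$. As $\lambda<1$, we obtain
$$\Erw Y_S\leq(2NU)^Ne^{-U|S|}.$$

We now apply Jensen's inequality, the subadditivity of the square root, and~(\ref{eq:K}). The factors $e^{\pm U|S|/2}$ cancel, and
$$\Xi(0)\leq N\ell+2\ln\Big(\sqrt{UN!/N^N}+(8NU)^{N/2}e^{-Q/8}\Big).$$
Together with~(\ref{eq:endL}) and Lemma~\ref{cons} this gives
$$\frac{\lambda^{N/2}}{e\sqrt N}\leq\sqrt{UN!/N^N}+(8NU)^{N/2}e^{-Q/8}.$$
Here $N!/N^N\leq e^{1-N}\sqrt N$ and $\lambda>1/e$. So for large $N$ the first term on the right is at most half the left side. Since $U=N^2$, we conclude that $Q\leq12N\ln N+O(N)\leq13N\ln N$. \qed

\subsection{Completing the proof of Proposition~\ref{melt}}\label{sec:amp}

Fix $h$ as in Proposition~\ref{forget}. We return to finite $k$ and unpinned data.

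\head{Combining the two directions.}
Let $q_0,q_1,q_\uparrow$ be the posterior probabilities that the root is constant $0$, is constant $1$, or flips from $0$ to $1$. Then $q_\uparrow/(q_\uparrow+q_0)$ is the posterior probability of a flip once the initial value $0$ of the root is disclosed. The mean of a posterior probability, conditioned on its event, can only grow with more information. Hence Proposition~\ref{forget}, with $\sigma_0$ and with $\sigma_L$ pinned, gives
$$\Erw\Big[\frac{q_\uparrow}{q_\uparrow+q_0}\ \Big|\uparrow\Big],\ \ \Erw\Big[\frac{q_\uparrow}{q_\uparrow+q_1}\ \Big|\uparrow\Big]\ \leq\ \frac{14\ln N}N.$$
By Markov's inequality, for large $N$ we have $\min(q_0,q_1)\geq100q_\uparrow$ with conditional probability at least $1/2$. As $\pr[\uparrow]=U/(2\kappa)$,
\begin{equation}\label{eq:seed}
2\,\Erw\min(q_0,q_1)\geq2\,\pr[\uparrow]\ \Erw\Big[\frac{\min(q_0,q_1)}{q_\uparrow}\ \Big|\uparrow\Big]\geq\frac{50U}\kappa.
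\end{equation}

\head{The rule on $\TT$.}
Disclose the tree and all states at a depth $R'$ to be fixed below. Then work upwards.
\begin{itemize}
\item At each clause, disclose the states of all children except the first one that is still active.
\item At each variable of height at least $h$, compute $q_0,q_1$ from what has been disclosed below it. If the variable is constant with value $i$, declare it \emph{hidden} with probability $\min(q_0,q_1)/q_i$. In all other cases disclose its state.
\end{itemize}
Given the information below it, a hidden variable is a uniform constant. A clause that is not relevant has two constant true children, and at least one of them is known to be so. Such a clause does not affect the posterior of its parent. Hence the probability that the root is hidden depends only on its relevant neighborhood.

Let $x_j$ be the probability that a constant variable of height $j\geq h$ is hidden. It equals the overlap of the laws of the information below the variable under its two values. By Lemma~\ref{sparse}, the first part of the rule changes the posterior at height $h$ only with probability $o_k(1/\kappa)$. So~(\ref{eq:seed}) gives $\kappa x_h\geq40U$.

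\head{Amplification.}
Let $y=1-(1-x_j)^{k-1}$ and $c'=c(1-\varphi)^{k-1}\leq c$. The clauses below a constant variable of height $j+1$ fall into four independent classes.
\begin{enumerate}
\item Clauses with a disclosed constant true child. Their law does not depend on the value of the variable.
\item Other clauses with a flipping child, including bonds. Their rate is at most $4c[(1+\varphi)^{k-1}-(1-\varphi)^{k-1}]+o_k(1)\leq9U$. So their overlap is at least $e^{-9U}$.
\item Clauses whose children are all disclosed, constant and false. Their rate is $c'(1-y)$, so their overlap is at least $e^{-c(1-y)}$.
\item Clauses with one hidden child and otherwise constant false children. Their rate is $2c'y$ for the sign that makes the variable's literal true, and $c'y$ for the other sign. Here $\int\sqrt{dP\,dP'}=e^{-(\sqrt2-1)^2c'y}$, so their overlap is at least $\frac12e^{-0.35cy}$.
\end{enumerate}
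Altogether,
\begin{equation}\label{eq:rec}
x_{j+1}\geq\tfrac12\exp(-9U-c+0.65\,cy).
\end{equation}
Since $cy\geq\frac12\min\{\kappa x_j,c\}$, this implies $\kappa x_{j+1}\geq\frac\lambda3\exp(-9U+0.3\min\{\kappa x_j,c\})$. Starting from $40U$, the quantity $\kappa x_j$ thus at least doubles until it exceeds $c$. One step later it exceeds $k^{1/4}$, so that $c(1-y)=o_k(1)$. A last application of~(\ref{eq:rec}) gives $x_{R'}\geq k^{-0.36}$ for some $R'=O_k(\ln\ln k)\leq R$.

\head{From $\TT$ to $\TT_s$.}
First disclose which clauses are waived, and everything below them. This information is independent of the rest. What remains of $\TT_s$ is the component of the root after each clause of $\TT$ is kept with probability $s$.

Given this component and its configuration, the removed branches are independent. Their law at a variable depends only on its label and its pending half-bonds. So we can regenerate them with fresh randomness and apply the above rule to the completed tree. Knowing which clauses were regenerated reveals nothing, because the thinning is independent of $\TT$. If the root is not hidden, we disclose the whole configuration. The root is hidden with probability $(1-\varphi)x_{R'}\geq k^{-2/5}$. \qed

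\section{Proof of Proposition~\ref{transfer}}\label{sec:transfer}

\head{Stopping.}
Let $W_i(\Phi,X)=\pr[\PHI_i=\Phi]\,w_{s_i}(\Phi,X)$. By Lemma~\ref{planted} we have $W_i\leq O(\sqrt n)P_{s_i}$.

Let $f_x$ be as in Lemma~\ref{conc}, for the function $f$ of Proposition~\ref{melt}. Let $Y_\alpha$ be the number of pending half-bonds of kind $\alpha$. Call $(\Phi,X)$ \emph{bad} at step $i$ if $\sum_xf_x<nk^{-2/5}/2$, or if some $Y_\alpha>2y_{s_i}$, or if $i=m$ and $(\Phi,X)\in\mathcal B$. By Lemmas~\ref{planted} and~\ref{conc}, $W_i(\text{bad})\leq e^{-2\delta n}$.

For the analysis, we kill the run when it first becomes bad. Let $A_i$ be the law of $(\PHI_i,X)$ on the runs that reach step $i$. We track
$$\Psi_i=D(A_i\|W_i)+\delta n\cdot\pr[\text{killed before step }i].$$
Step 1 samples exactly from $W_0$, so $\Psi_0=0$. By the log-sum inequality, killing a mass $a$ lowers $D$ by at least $a\ln(ae^{2\delta n})\geq\delta na-e^{-\delta n}$. So each killing raises $\Psi$ by at most $e^{-\delta n}$.

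We first ignore the conditioning on $\mathcal E$. Write $s=s_i$ and $ds=s_{i+1}-s_i$.

\head{Inserting a clause.}
Let $\omega(X,a)$ be the factor by which a new clause $a$ multiplies $w_s$, summed over its roles:
$$\omega(X,a)=\eps+(1-\eps)\Big(\psi_a+\frac{\#\{\text{ways for $a$ to join two pending half-bonds}\}}{\mu(1-s)^2}\Big).$$
Fix the formula and the tuple $I$ of variables of $a$, and let $\bar\omega(X)$ be the average of $\omega$ over the signs. By~(\ref{eq:lin}), and as $1-s=\Omega_k(1/\ln k)$,
\begin{equation}\label{eq:small}
\sum_{\rm signs}|\omega-1|\leq k^3.
\end{equation}

The tuple is good with probability $1-o(1)$. If it is not, waiving $a$ raises $D$ by $\ln(1/\eps)\leq k$ per unit of mass. Suppose that it is good. Let $\nu$ be the law proportional to $w_s(\PHI_i,\cdot)$ on the block, given the configuration outside. Let $\Delta$ be the conditional relative entropy of the algorithm's actual law on the block with respect to $\nu$. By the chain rule, the resampling changes $D$ by
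\begin{equation}\label{eq:step}
-\Delta-\Erw\ln\nu(\omega)
\end{equation}
per unit of mass.

Generate the side information $\mathcal Y$ of Proposition~\ref{melt} independently in the $k$ trees, and let $\zeta=\nu(\omega\mid\mathcal Y)\geq\eps$. Changing the value of a constant variable has the same effect on $\omega$ as changing its sign in $a$. So if $j$ roots are hidden, $\zeta$ is an average of $\omega$ over $2^j$ sign patterns. By~(\ref{eq:small}), the sign average of $(\zeta-1)^2$ is at most $k^62^{-k-j}$. The sign average of $\zeta$ is $\bar\omega$.

Now use Jensen's inequality and the bound $-\ln\zeta\leq1-\zeta+4k(\zeta-1)^2$, valid for $\zeta\geq\eps$. It follows that the sign average of $-\ln\nu(\omega)$ is at most $\nu(G)$, where
$$G(X)=1-\bar\omega(X)+4k^72^{-k}\prod_{x\in I}(1-f_x/2),\qquad|G|\leq k^82^{-k}.$$
By Pinsker's inequality, replacing $\nu$ by the actual law changes the mean of $G$ by at most
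$$2k^82^{-k}\sqrt{\min\{\Delta,1\}}\leq\min\{\Delta,1\}+k^{16}4^{-k}.$$
The first term is absorbed by $-\Delta$ in~(\ref{eq:step}).

Finally we average over $I$. On a pair that is not bad, $\prod_{x\in I}(1-f_x/2)$ has mean at most $\exp(-k^{3/5}/4)$. Hence the insertion raises $D$ by at most
\begin{equation}\label{eq:ins}
\Erw[1-\Erw_a\omega]+2^{-k}e^{-k^{0.58}},
\end{equation}
where the outer expectation is over the surviving runs.

\head{Advancing the parameter.}
Below, sums over $\{\alpha,\alpha'\}$ range over the $b\kappa/\mu$ pairs of matching kinds. By~(\ref{eq:lin}) and~(\ref{eq:w}),
\begin{align*}
\Erw_a\omega-1&=ds\Big[-\frac{cn}k-cn_{\rm f}+\frac\kappa{n\mu(1-s)^2}\sum_{\{\alpha,\alpha'\}}Y_\alpha Y_{\alpha'}\Big],\\
\ln\frac{w_{s+ds}}{w_s}&=ds\Big[\frac{cn}k+nb+cn_{\rm f}-\frac1{1-s}\sum_\alpha Y_\alpha\Big]+O\Big(\frac{\ln n}n\Big).
\end{align*}
The error term covers the change of the counts during the resampling. The two brackets add up to
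$$\frac1{(1-s)y_s}\sum_{\{\alpha,\alpha'\}}(Y_\alpha-y_s)(Y_{\alpha'}-y_s)\ \geq\ -\frac V{1-s},\qquad\text{where }V=\sum_\alpha\frac{(Y_\alpha-y_s)^2}{y_s}.$$
Thus all first-order terms cancel.

A Poisson variable has Gaussian tails up to twice its mean. So by Lemma~\ref{planted} and H\"older's inequality there is $C'=C'(N,L)$ such that $\sum_{\text{not bad}}W_ie^{V/C'}=O(n)$. By~(\ref{eq:ent}), $\Erw V\leq C'(\Psi_i+O(\ln n))$. Combining this with~(\ref{eq:ins}), we get
\begin{equation}\label{eq:gron}
\Psi_{i+1}\leq\Big(1+\frac{C'\,ds}{1-s}\Big)\Psi_i+2^{-k}e^{-k^{0.58}}+o(1).
\end{equation}

\head{Conditioning on $\mathcal E$.}
Given $\PHI\in\mathcal E$ and $\PHI_i$, the next clause is still independent of $X$ and of the marks. Let $\Lambda_i$ be the expected relative entropy of its law with respect to the uniform one. Then $\sum_i\Lambda_i=-\ln\pr[\PHI\in\mathcal E]=O(1)$.

The conditioning adds at most $\Lambda_i$ to the increment of $D$. The quantity~(\ref{eq:step}), with $\Delta$ replaced by $\min\{\Delta,1\}$, is $O(k)$ in absolute value. So by Pinsker's inequality its mean changes by $O(k\sqrt{\Lambda_i})$. Tuples are still good with probability $1-o(1)$. Summed over all steps, these corrections are $o(n)$.

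Since $m\leq2^kn$, iterating~(\ref{eq:gron}) now gives
$$\Psi_m\leq(1-s_m)^{-C'}\big(e^{-k^{0.58}}+o(1)\big)n\leq\delta n/4.$$
After the final killing, $D\geq-O(\ln n)$ by~(\ref{eq:ent}). Hence the run is killed with probability at most $1/4+o(1)$, and a surviving run ends outside $\mathcal B$. \qed

\section{Proof of Proposition~\ref{repair}}\label{sec:rep}

In this section, truth and support refer to $\sigma_0$. No variable has rank $0$. A variable has \emph{rank} at most $j$ if every clause that it supports has a false literal whose variable has rank at most $j-1$. Let $B_0$ consist of the variables that occur in a violated clause or do not have rank at most $R$.

A clause is \emph{endangered} by a set $B$ of variables if the variables of all its true literals lie in $B$. Let $j_a(B)$ be the number of slots of $a$ that hold a variable of $B$. Put
$${\rm ex}(B)=\sum_{a\text{ endangered by }B}(j_a(B)-1)_+\ -\ |B|.$$

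\begin{lemma}\label{exp}
With $P_{s_m}$-probability at least $1-e^{-3\delta n}$ we have $|B_0|\leq2\beta n$, and ${\rm ex}(B)\leq|B|/(3R)$ for all $B$ with $k\beta n\leq|B|\leq2k\beta n$.
\end{lemma}
\begin{proof}
Violated clauses are waived, so their number is Poisson with mean at most $\eps n$.

Let $x_j$ be the probability that the root of $\TT_{s_m}$ has rank at most $j$. A constant root supports a Poisson number of clauses, of mean at most $c$, whose children carry independent copies of the tree. So $x_{j+1}\geq(1-\varphi)\exp(-c(1-x_j)^{k-1})$. Then $\kappa x_1\geq\lambda-o_k(1)$, and as long as $\kappa x_j\leq c^{1/3}$,
$$\kappa x_{j+1}\geq(\lambda-o_k(1))e^{\kappa x_j}\geq(e\lambda-o_k(1))\,\kappa x_j.$$
As $e\lambda>1$, we pass $c^{1/3}$ within $O_k(\ln\ln k)$ steps. Two steps later $x_j\geq1/2$.

An arbitrary root supports at most $c+1$ clauses on average. Each of them has at least $k-2$ children that carry independent copies of the tree. Hence $1-x_R\leq(c+1)2^{2-k}$. Supported clauses are relevant, so Lemma~\ref{conc} gives the bound on $|B_0|$.

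For the second claim, condition on the labels and on the pending half-bonds. Except with probability $e^{-\Omega_k(n/\kappa)}$, each kind has $\Omega_k(n/\kappa)$ used half-bonds, and these are matched uniformly. Fix $B$ and let $y=n/(k^3|B|)$. We bound the mean of $y^{{\rm ex}(B)+|B|}$.

Endangered non-bond clauses with $j_a=j$ have intensity at most $n(2k|B|/n)^j$. They contribute a factor of at most $\exp\sum_{j\geq2}n(2k|B|/n)^jy^{j-1}\leq e^{|B|}$. A variable supports at most one bond, so at most $|B|$ bonds are endangered. Each further slot of such a bond hits $B$ with conditional probability $O_k(\kappa|B|/n)$. So the bonds contribute at most $e^{|B|}$ as well.

By Markov's inequality and the union bound, some set of a given size $v$ in our range fails with probability at most
$$(en/v)^v\,e^{2v}\,y^{-(1+1/(3R))v}=\big(e^3k^3y^{-1/(3R)}\big)^v\leq e^{-v},$$
because $\ln y\geq k^{1/4}/2$. Summing over $v$ completes the proof.
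\end{proof}

Let $\mathcal B$ be the exceptional event of Lemma~\ref{exp}.

\head{The procedure.}
Start with $B=B_0$. An \emph{attempt} builds a set $F$ disjoint from $B$ as follows. Each clause that is endangered by $B$ and has a variable outside $B$ \emph{picks} one such variable and puts it into $F$. Each clause supported by some $x\in F$ picks the variable of a false literal that has smaller rank than $x$. It puts this variable into $F$, unless it lies in $B$.

For each $x\in F$ remember the first clause that picked it. Since ranks decrease, tracing back from $x$ gives a \emph{path} of at most $R$ variables of $F$. The attempt \emph{fails} in either of two cases.
\begin{enumerate}
\item A clause supported by some $x\in F$ picks a variable of $B$. Then let $T$ be the path of $x$.
\item A clause with $J\geq2$ true literals is endangered by $B\cup F$ but not by $B$. Then let $T$ be the union of the paths of those variables of its true literals that lie in $F$.
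\end{enumerate}
After a failure, choose one offending clause, replace $B$ by $B\cup T$, and make a new attempt.

\head{Termination.}
Consider the effect of a failure on ${\rm ex}(B)$. The clauses that first picked the variables of $T$ are distinct. Each of them raises the sum in the definition of ${\rm ex}$ by at least one, which pays for $|T|$. Here we use that every clause endangered by $B$ meets $B$, since $B\supseteq B_0$.

The offending clause is not among these. It adds at least $1$ in Case 1, where $|T|\leq R$. It adds at least $J-1$ in Case 2, where $|T|\leq JR$. So ${\rm ex}$ grows by at least $|T|/(2R)$, and at all times
$${\rm ex}(B)\geq\frac{|B|-|B_0|}{2R}-|B_0|\geq\frac{|B|}{2R}-3\beta n.$$
Each failure adds between $1$ and $kR$ variables. If $|B|$ ever passed $k\beta n$, the displayed bound would contradict Lemma~\ref{exp}. Thus some attempt succeeds, with $|B|\leq k\beta n\leq n/100$.

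\head{The assignment.}
By Fact~\ref{hall} and Hall's theorem, the clauses that lie entirely inside $B$ can be matched to distinct variables of their own. Set these variables so as to satisfy their clauses, flip the variables of $F$, and keep all other values.

A clause that is not endangered by $B\cup F$ keeps a true literal. A clause endangered by $B$ either lies inside $B$ or has picked a false literal, which is now true. Any other clause is supported by a variable of $F$, because Case 2 did not occur. The variable that it picked lies in $F$, because Case 1 did not occur. Hence all clauses are satisfied. \qed

\end{document}
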